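\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,a4wide,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Cont}{\textup C}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\T}{\mathbb T}
\newcommand*{\U}{\mathcal U}
\newcommand*{\cc}{\mathfrak c}
\newcommand*{\pp}{\mathfrak p}
\newcommand*{\ee}{\mathrm e}
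\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}
\title[Outer automorphisms that are inner in the bidual]{Outer automorphisms of simple \(\Cst\)-algebras\\ that are inner in the bidual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automorphism of a \(\Cst\)-algebra is universally weakly inner if a unitary in the bidual implements it. Lance proved that such automorphisms of UHF algebras are inner, and Kishimoto extended this to all separable simple \(\Cst\)-algebras. We show in ZFC that the statement is false for general simple \(\Cst\)-algebras. One counterexample is an automorphism of order two of a simple, unital AF algebra that has a unique trace and acts irreducibly on a separable Hilbert space. Another lives on an algebra of density~\(\aleph_1\). A third acts nontrivially on \(K_1\), so it is not even approximately inner.

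The crossed products give \(\Cst\)-irreducible inclusions where no pure state extends uniquely, and compact group actions without invariant factor states. In the positive direction, we extend Kishimoto's theorem to separably represented, simple, unital \(\Cst\)-algebras of density less than the cardinal~\(\pp\).
\end{abstract}
\subjclass[2020]{46L40, 46L55, 03E35}
\maketitle

\section{Introduction}

An automorphism of a \(\Cst\)-algebra may be outer and yet become inner in the von Neumann algebra generated by every representation. The study of these \emph{universally weakly inner} automorphisms goes back to Kadison and Ringrose~\cite{KR}, and it is a classical problem whether they are all inner when the algebra is simple. Lance~\cite{Lance} proved this for UHF algebras, and his method also covers separable simple AF algebras. Kishimoto recorded the problem as open for general simple \(\Cst\)-algebras in \cite[p.~89]{KisFlows}, where he solved its analogue for one-parameter groups. He settled the separable case in~\cite{KisOuter}, by showing that an outer automorphism then moves some pure state to an inequivalent one. Versions for nonsimple separable algebras are due to Olesen--Pedersen~\cite{OP} and Wright~\cite{Wright}.

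Much of the surrounding theory needs no countability assumption. Outer actions of discrete groups on arbitrary simple \(\Cst\)-algebras are aperiodic, have simple reduced crossed products and satisfy a Galois correspondence, see \cite{KisOuter,CS,KM26}. That aperiodicity excludes universal weak innerness, however, is known only under further hypotheses such as separability, see \cite[Theorem~2.13]{KM18}. To our knowledge, the problem for nonseparable simple algebras has remained open.

We answer it in the negative, using only the usual axioms of set theory. An action of a discrete group~\(H\) on~\(A\) is called universally weakly inner if a group homomorphism from~\(H\) to the unitary group of~\(A^{**}\) implements it. The \emph{density} of~\(A\) is the least cardinality of a dense subset, and \(\cc=2^{\aleph_0}\). Our main result, proven in Section~\ref{sec:CAR}, is the following:

\begin{thmx}[Outer actions that are inner in the bidual]\label{thm:A}
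Let~\(H\) be a nontrivial countable abelian group. There is an outer, universally weakly inner action of~\(H\) on a simple, unital, nuclear \(\Cst\)-algebra~\(A\) with the following properties:
\begin{enumerate}
\item \(A\) has a unique tracial state;
\item \(A\) has density~\(\cc\) and an irreducible representation on a separable Hilbert space;
\item if~\(H\) is a torsion group, then~\(A\) is AF, that is, the closure of a directed union of finite-dimensional \(\Cst\)-subalgebras.
\end{enumerate}
\end{thmx}

The case \(H=\Z/2\) shows that already the theorem for simple AF algebras depends on separability. If we give up the trace and the separable representation, then the failure occurs at the first uncountable cardinal (see Section~\ref{sec:Cuntz}):

\begin{thmx}[Examples of the least possible density]\label{thm:B}
Every nontrivial abelian group~\(H\) has an outer, universally weakly inner action on a simple, unital, nuclear, purely infinite \(\Cst\)-algebra of density \(\max\{\abs{H},\aleph_1\}\).
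\end{thmx}

One might still hope that universally weakly inner automorphisms of simple \(\Cst\)-algebras are approximately inner. This is false as well (see Section~\ref{sec:rotation}):

\begin{thmx}[Nontrivial action on K-theory]\label{thm:C}
There is a simple, unital, nuclear \(\Cst\)-algebra~\(A\) with a universally weakly inner automorphism that induces an automorphism of infinite order of \(K_1(A)\).
\end{thmx}

The closest earlier examples come from Naimark's problem. Assuming the diamond principle, Akemann and Weaver~\cite{AW} built a nonelementary simple \(\Cst\)-algebra with only one irreducible representation, and Vaccaro~\cite{Vaccaro} built one that also has an outer automorphism. Counterexamples to Naimark's problem in ZFC were found recently in \cite{Tanaka,OpenAI}. An automorphism of such an algebra is implemented in its irreducible representation, but this gives no control over representations of types II and~III. For von Neumann algebras, Haagerup and Størmer~\cite{HS} found a nonseparable \(\mathrm{II}_1\) factor with an outer automorphism that moves each normal state to a unitarily equivalent one. We use none of these constructions.

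All our algebras are crossed products \(B\rtimes\Gamma\) by an uncountable abelian group~\(\Gamma\) of automorphisms of a familiar simple \(\Cst\)-algebra~\(B\). We start with an outer automorphism of~\(B\) and choose a commuting group~\(\Gamma\) so that, for each state, some element of~\(\Gamma\) agrees with this automorphism on a corner of~\(B^{**}\) that the state sees. This makes the automorphism inner in the bidual of the crossed product. Since it stays outside~\(\Gamma\) modulo inner automorphisms, it remains outer on the crossed product itself.

The examples also show that several results about inclusions and compact group actions need their separability assumptions. A separable aperiodic inclusion has a dense set of pure states with unique extension, see~\cite{KM22}. A faithful action of a second countable compact group on a separable \(\Cst\)-algebra with a \(\Cst\)-irreducible fixed-point inclusion is a quasi-product action, and so it has an invariant pure state, see \cite{BEEK,Izumi} and \cite[Section~5]{KM26}. Both conclusions fail for our examples (see Section~\ref{sec:inclusions}):

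\begin{thmx}[Inclusions and dual actions]\label{thm:D}
Let~\(\alpha\) be an outer, universally weakly inner action of a nontrivial abelian group~\(H\) on a simple, unital \(\Cst\)-algebra~\(A\). Let \(C\defeq A\rtimes_\alpha H\) and let~\(\widehat\alpha\) be the dual action. Then \(A\subseteq C\) is \(\Cst\)-irreducible and aperiodic, but
\begin{enumerate}
\item\label{D1} \(H\) acts trivially on the spectrum of~\(A\), and no pure state of~\(A\) extends uniquely to~\(C\);
\item\label{D2} if~\(\pi\) is a factor representation of~\(C\) and \(\chi\in\widehat H\setminus\{1\}\), then \(\pi\) and \(\pi\circ\widehat\alpha_\chi\) are disjoint. In particular, \(\widehat\alpha_\chi\) fixes no factor state.
\end{enumerate}
\end{thmx}

Together with Theorem~\ref{thm:A}, part~\ref{D1} shows in ZFC that residual proper outerness does not imply essential freeness. This question was left open by Pitts, Smith and Zarikian in the appendix of~\cite{PSZ}.

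Finally, ZFC does not allow us to replace~\(\cc\) by~\(\aleph_1\) in Theorem~\ref{thm:A}. The reason is the following extension of Kishimoto's theorem, where~\(\pp\) is the pseudo-intersection number (see Section~\ref{sec:small}):

\begin{thmx}[Algebras of small density]\label{thm:E}
Let~\(A\) be a simple, unital \(\Cst\)-algebra of density less than~\(\pp\) that is represented on a separable Hilbert space. For every outer automorphism~\(\alpha\) of~\(A\), there is a pure state~\(\psi\) that is not equivalent to \(\psi\circ\alpha\). Hence all universally weakly inner automorphisms of~\(A\) are inner.
\end{thmx}

Section~\ref{sec:criterion} contains the general criterion behind the examples. Sections \ref{sec:CAR}--\ref{sec:rotation} apply it to the CAR algebra, to Cuntz algebras and to irrational rotation algebras, and may be read independently of each other. The last two sections prove Theorems \ref{thm:D} and~\ref{thm:E}.

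\section{Crossed products and universal weak innerness}
\label{sec:criterion}

All groups that act are discrete, except for dual groups. We write \(\U(A)\) for the unitary group of~\(A\). States, representations and automorphisms keep their names when we extend them normally to the bidual.

\begin{definition}[compare {\cite[Definition~2.12]{KM18}}]
An action~\(\alpha\) of a group~\(H\) on a unital \(\Cst\)-algebra~\(A\) is \emph{outer} if \(\alpha_h\) is not inner for \(h\neq1\). It is \emph{universally weakly inner} if there is a homomorphism \(v\colon H\to\U(A^{**})\) with \(\alpha_h(a)=v_hav_h^*\) for all \(h\in H\), \(a\in A\).
\end{definition}

The following two facts hold without separability.

\begin{theorem}[Kishimoto {\cite[Lemma~1.1 and Theorem~3.1]{KisOuter}}, see also {\cite[Theorem~2.13]{KM18}}]
\label{thm:Kishimoto}
Let~\(B\) be a simple, unital \(\Cst\)-algebra.
\begin{enumerate}
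\item\label{K1} If~\(\theta\) is an outer automorphism of~\(B\), \(b\in B\), \(\varepsilon>0\), and \(L\subseteq B\) is a nonzero hereditary \(\Cst\)-subalgebra, then there is a positive \(d\in L\) with \(\norm{d}=1\) and \(\norm{db\theta(d)}<\varepsilon\).
\item\label{K2} The reduced crossed product of~\(B\) by an outer action of a discrete group is simple.
\end{enumerate}
\end{theorem}

For the rest of this section, we fix a unital \(\Cst\)-algebra~\(B\), a commutative unital \(\Cst\)-subalgebra \(D\subseteq B\), and an abelian group~\(G\) of automorphisms of~\(B\) that fix~\(D\) pointwise. We also fix a subgroup \(\Gamma\subseteq G\) and a homomorphism \(\rho\colon H\to G\) from an abelian group~\(H\). Let
\[
A\defeq B\rtimes\Gamma .
\]
As~\(\Gamma\) is amenable, the full and reduced crossed products agree, and~\(A\) is nuclear if~\(B\) is. Let \((u_\gamma)_{\gamma\in\Gamma}\) be the canonical unitaries and \(E\colon A\to B\) the canonical conditional expectation. Since~\(G\) is abelian,
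\[
\alpha_h(bu_\gamma)\defeq\rho_h(b)u_\gamma,\qquad h\in H,\ b\in B,\ \gamma\in\Gamma,
\]
defines an action of~\(H\) on~\(A\).

\begin{definition}\label{def:shadow}
We call \(\rho\) and~\(\Gamma\) \emph{jointly outer} if \(\rho_h\gamma\) is outer for all \((h,\gamma)\neq(1,1)\) in \(H\times\Gamma\). We say that~\(\Gamma\) \emph{shadows}~\(\rho\) if, for every state~\(\varphi\) of~\(B\), there are a projection \(q\in D^{**}\) with \(\varphi(q)>0\) and homomorphisms \(\sigma\colon H\to\Gamma\) and \(w\colon H\to\U(D)\) such that
\begin{equation}\label{eq:shadow}
q\,\rho_h(b)\,q=q\,w_h\sigma_h(b)w_h^*\,q\qquad\text{for all }h\in H,\ b\in B.
\end{equation}
\end{definition}

The unitaries~\(w_h\) will differ from~\(1\) only in Section~\ref{sec:rotation}.

\begin{lemma}\label{lem:outer}
If~\(B\) is simple and \(\rho\) and~\(\Gamma\) are jointly outer, then~\(A\) is simple and~\(\alpha\) is outer.
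\end{lemma}

\begin{proof}
Simplicity follows from Theorem~\ref{thm:Kishimoto}.\ref{K2}. Assume \(\alpha_h=\Ad x\) with \(x\in\U(A)\). Some Fourier coefficient \(x_\gamma\defeq E(xu_\gamma^*)\) is nonzero. The relation \(xb=\rho_h(b)x\) gives \(x_\gamma\gamma(b)=\rho_h(b)x_\gamma\) for all \(b\in B\). So \(x_\gamma^*x_\gamma\) and \(x_\gamma x_\gamma^*\) are central in~\(B\), and~\(x_\gamma\) is a scalar multiple of a unitary. Then \(\rho_h\gamma^{-1}\) is inner, which forces \(h=1\).
\end{proof}

The next proof uses the standard fact that innerness passes from a corner of a von Neumann algebra to its central support, see \cite[Section~8.9]{Pedersen}. We give the argument because we need a group homomorphism.

\begin{proposition}\label{pro:criterion}
If~\(\Gamma\) shadows~\(\rho\), then~\(\alpha\) is universally weakly inner.
\end{proposition}

\begin{proof}
We have \(D^{**}\subseteq B^{**}\subseteq A^{**}\), and we let~\(A^{**}\) act on the Hilbert space~\(\mathcal H\) of the universal representation. Call a central projection \(z\in A^{**}\) \emph{good} if there is a homomorphism \(v\colon H\to\U(zA^{**})\) with \(v_hx=\alpha_h(x)v_h\) for all \(x\in A^{**}\). We must show that~\(1\) is good.

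Let \(q,\sigma,w\) satisfy~\eqref{eq:shadow}. We claim that the central support~\(z\) of~\(q\) in~\(A^{**}\) is good. The algebra generated by~\(D^{**}\) and the unitaries~\(u_\gamma\) is commutative, and~\(\alpha\) fixes it pointwise. It contains~\(q\) and \(t_h\defeq w_hu_{\sigma_h}\). So \(h\mapsto t_h\) is a homomorphism, and
\[
q\alpha_h(bu_\gamma)q=q\rho_h(b)q\,u_\gamma=qt_hbt_h^*q\,u_\gamma=qt_h(bu_\gamma)t_h^*q .
\]
By linearity and normality,
\begin{equation}\label{eq:corner}
qt_h^*\alpha_h(x)t_hq=qxq\qquad\text{for all }x\in A^{**}.
\end{equation}
The vectors \(xq\xi\) for \(x\in A^{**}\), \(\xi\in\mathcal H\) span a dense subspace of \(z\mathcal H\). Define
\[
v_h(xq\xi)\defeq\alpha_h(x)t_hq\xi .
\]
Equation~\eqref{eq:corner} for \(y^*x\) says that this formula preserves the inner product of \(xq\xi\) and \(yq\eta\). So it defines an isometry of \(z\mathcal H\). We have \(v_1=z\) and
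\[
v_hv_k(xq\xi)=\alpha_h\bigl(\alpha_k(x)t_k\bigr)t_hq\xi=\alpha_{hk}(x)t_{hk}q\xi=v_{hk}(xq\xi).
\]
Thus~\(v\) is a unitary representation on \(z\mathcal H\). By its definition, \(v_h\) commutes with the commutant of~\(A^{**}\) and satisfies \(v_hx=\alpha_h(x)v_h\). Hence \(v_h\in zA^{**}\), and the claim follows.

Central subprojections of good projections are good, and so are orthogonal sums of good projections. Therefore, the sum~\(z_0\) of a maximal orthogonal family of nonzero good projections is good and dominates all good projections. If \(z_0\neq1\), there is a state~\(\psi\) of~\(A\) with \(\psi(z_0)=0\). Apply Definition~\ref{def:shadow} to~\(\psi|_B\). The resulting projection~\(q\) satisfies \(\psi(q)>0\), while \(q\le z_0\) by the claim. This contradiction shows \(z_0=1\).
\end{proof}

\section{Examples coming from the CAR algebra}
\label{sec:CAR}

Let \(\N=\{1,2,\dotsc\}\) and \(B\defeq\bigotimes_{\N}M_2\). Its diagonal is \(D=\Cont(X)\) with \(X\defeq\{0,1\}^{\N}\). We identify projections in~\(D\) with clopen subsets of~\(X\). For a finite interval \(I\subseteq\N\), let \(B_I\) and~\(D_I\) be the corresponding tensor factors. We write~\(\tau\) both for the trace of~\(B\) and for the Bernoulli measure it induces on~\(X\). Let \(\mathcal R\defeq\pi_\tau(B)''\).

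A \emph{block sequence} is a sequence \(e=(e_n)_{n\in\N}\) of projections \(e_n\in D_{I_n}\setminus\{0,1\}\), where the~\(I_n\) are finite intervals with \(\max I_n<\min I_{n+1}\). For \(\lambda\in\T^{\N}\), define an automorphism of~\(B\) by the pointwise limit
\[
\theta_{e,\lambda}\defeq\lim_{N\to\infty}\Ad\prod_{n\le N}(1-e_n+\lambda_ne_n).
\]
The map \(\lambda\mapsto\theta_{e,\lambda}\) is a homomorphism. Let~\(G\) be the group generated by all these automorphisms. Each element of~\(G\) fixes~\(D\) pointwise and is implemented on each \(B_{[1,N]}\) by a unitary in some \(D_{[1,M]}\). Hence~\(G\) is abelian. Let \(G_\tau\subseteq G\) be the subgroup of those automorphisms whose extension to~\(\mathcal R\) is inner.

\begin{lemma}\label{lem:blocks}
Let \(\theta=\theta_{e,\lambda}\).
\begin{enumerate}
\item\label{b1} If \(\lambda_n\not\to1\), then~\(\theta\) is outer. If, in addition, \(\tau(e_n)=1/2\) for all~\(n\), then \(\theta\notin G_\tau\).
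\item\label{b2} If \(\sum_n\tau(e_n)<\infty\), then \(\theta\in G_\tau\).
\item\label{b3} Let \(F\subseteq X\) be a closed set on which each function~\(e_n\) is constant, and let \(q\defeq1_F\in D^{**}\). Then \(q\theta(b)q=qbq\) for all \(b\in B\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose nonzero partial isometries \(y_n\in e_nB_{I_n}(1-e_n)\), with \(y_ny_n^*=e_n\) if \(\tau(e_n)=1/2\). They form a central sequence in~\(B\), and also in~\(\mathcal R\) for the norm \(\norm{\cdot}_2\). We have \(\theta(y_n)=\lambda_ny_n\). If~\(\theta\) is inner, then \(\abs{\lambda_n-1}=\norm{\theta(y_n)-y_n}\to0\). If \(\theta\in G_\tau\) and \(\tau(e_n)=1/2\) for all~\(n\), then \(\abs{\lambda_n-1}=\sqrt2\,\norm{\theta(y_n)-y_n}_2\to0\). This proves~\ref{b1}.

In the situation of~\ref{b2}, the products that define~\(\theta\) converge \(\tau\)-almost everywhere by the Borel--Cantelli Lemma. So they converge strongly to a unitary in~\(\mathcal R\), which implements~\(\theta\).

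For~\ref{b3}, each of these products is constant on~\(F\). So its product with~\(q\) is a scalar multiple of~\(q\), and the assertion follows by passing to the limit.
\end{proof}

\begin{lemma}\label{lem:singular}
Let~\(\mu\) be a Borel probability measure on~\(X\) that is singular to~\(\tau\). There is a block sequence~\(e\) with \(\tau(e_n)=1/2\) and \(\mu(e_n)<2^{-n-1}\) for all~\(n\).
\end{lemma}

\begin{proof}
Given \(N\ge0\) and \(\varepsilon>0\), it suffices to find \(M>N\) and a projection \(p\in D_{(N,M]}\) with \(\tau(p)=1/2\) and \(\mu(p)<\varepsilon\). Take a Borel set~\(Z\) with \(\mu(Z)=1\) and \(\tau(Z)=0\). Its saturation under changes of the first~\(N\) coordinates is still \(\tau\)-null. So the images of \(\mu\) and~\(\tau\) on \(\{0,1\}^{(N,\infty)}\) are mutually singular. By regularity, there are \(M>N\) and a projection \(p'\in D_{(N,M]}\) with \(\mu(p')<\varepsilon\) and \(\tau(p')>1/2\). Let~\(p\) be a sum of exactly \(2^{M-N-1}\) minimal projections of \(D_{(N,M]}\) below~\(p'\).
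\end{proof}

Now let~\(H\) be a nontrivial countable abelian group. Choose a countable set \(\Xi\subseteq\widehat H\) of characters that separates the points of~\(H\), and a bijection \(\N\to\Xi\times\N\), \(n\mapsto(\chi_n,k_n)\). For a block sequence~\(e\) and \(S\subseteq\N\), define a homomorphism \(\beta^{e,S}\colon H\to G\) by
\[
\beta^{e,S}_h\defeq\theta_{e,\lambda},\qquad\text{where}\quad
\lambda_n=\begin{cases}\chi_n(h)&\text{if }k_n\in S,\\1&\text{otherwise.}\end{cases}
\]
Fix a block sequence~\(a\) with \(\tau(a_n)=2^{-n}\) and put \(\rho\defeq\beta^{a,\N}\). By Lemma~\ref{lem:blocks}, \(\rho(H)\subseteq G_\tau\) and~\(\rho_h\) is outer for \(h\neq1\). We construct~\(\Gamma\) by a diagonal argument in the style of Bernstein.

\begin{proposition}\label{pro:Gamma}
There is a subgroup \(\Gamma\subseteq G\) that shadows~\(\rho\), satisfies \(\Gamma\cap G_\tau=\{1\}\), and is isomorphic to a direct sum of~\(\cc\) copies of~\(H\).
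\end{proposition}

\begin{proof}
Let~\(\mathcal S\) be a family of~\(\cc\) infinite subsets of~\(\N\) with pairwise finite intersections. Let~\(e\) be a block sequence with \(\tau(e_n)=1/2\) for all~\(n\). Then
\begin{equation}\label{eq:distinct}
\beta^{e,S}_h\bigl(\beta^{e,S'}_{h'}\bigr)^{-1}\notin G_\tau
\qquad\text{for }S\neq S'\text{ in }\mathcal S,\quad h\in H\setminus\{1\},\quad h'\in H.
\end{equation}
Indeed, pick \(\chi\in\Xi\) with \(\chi(h)\neq1\). The automorphism in~\eqref{eq:distinct} has the form \(\theta_{e,\lambda}\), and \(\lambda_n=\chi(h)\) for the infinitely many~\(n\) with \(\chi_n=\chi\) and \(k_n\in S\setminus S'\). So Lemma~\ref{lem:blocks}.\ref{b1} applies.

List the Borel probability measures on~\(X\) that are singular to~\(\tau\) as \((\mu_\xi)_{\xi<\cc}\). Let~\(e^\xi\) be a block sequence for~\(\mu_\xi\) as in Lemma~\ref{lem:singular}. We choose \(S_\xi\in\mathcal S\) and \(\beta^\xi\defeq\beta^{e^\xi,S_\xi}\) by transfinite recursion. At stage~\(\xi\), let~\(\Lambda_\xi\) be the group generated by \(\beta^\eta(H)\) for \(\eta<\xi\). It has fewer than~\(\cc\) elements. By~\eqref{eq:distinct}, for each coset of~\(G_\tau\) there is at most one \(S\in\mathcal S\) such that this coset contains \(\beta^{e^\xi,S}_h\) for some \(h\neq1\). So we may choose~\(S_\xi\) with
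\begin{equation}\label{eq:independent}
\beta^\xi_h\notin G_\tau\Lambda_\xi\qquad\text{for all }h\in H\setminus\{1\}.
\end{equation}
Put \(\sigma^\xi_h\defeq\beta^\xi_h\rho_h\), and let~\(\Gamma\) be the group generated by all~\(\sigma^\xi_h\). Consider a product \(\sigma^{\xi_1}_{h_1}\dotsm\sigma^{\xi_m}_{h_m}\) with \(m\ge1\), \(\xi_1<\dotsb<\xi_m\) and \(h_m\neq1\). Since \(\rho(H)\subseteq G_\tau\), it lies in \(\beta^{\xi_m}_{h_m}G_\tau\Lambda_{\xi_m}\). So it is not in~\(G_\tau\) by~\eqref{eq:independent}. Thus \(\Gamma\cong\bigoplus_{\xi<\cc}H\) and \(\Gamma\cap G_\tau=\{1\}\).

It remains to check that~\(\Gamma\) shadows~\(\rho\). Let~\(\varphi\) be a state of~\(B\) and let~\(\mu\) be the measure defined by~\(\varphi|_D\). Assume first that \(\mu=\mu_\xi\) for some~\(\xi\). The closed set \(F\defeq X\setminus\bigcup_ne^\xi_n\) has \(\mu(F)\ge1/2\). For \(q\defeq1_F\), Lemma~\ref{lem:blocks}.\ref{b3} gives
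\[
q\sigma^\xi_h(b)q=q\beta^\xi_h(\rho_h(b))q=q\rho_h(b)q .
\]
This is~\eqref{eq:shadow} with \(\sigma=\sigma^\xi\) and \(w=1\).

Assume now that~\(\mu\) is not singular to~\(\tau\). For finite \(J\subseteq\N\), let~\(F_J\) be the closed set of points that belong to~\(a_n\) exactly when \(n\in J\). These countably many sets cover~\(X\) up to a \(\tau\)-null set by the Borel--Cantelli Lemma. So \(\mu(F_J)>0\) for some~\(J\). For \(q\defeq1_{F_J}\), Lemma~\ref{lem:blocks}.\ref{b3} gives~\eqref{eq:shadow} with \(\sigma=1\) and \(w=1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take~\(\Gamma\) from Proposition~\ref{pro:Gamma} and let \(A\defeq B\rtimes\Gamma\). If \(\gamma\in\Gamma\setminus\{1\}\), then \(\rho_h\gamma\notin G_\tau\), and so \(\rho_h\gamma\) is outer. The automorphisms~\(\rho_h\) for \(h\neq1\) are outer as well. Thus \(\rho\) and~\(\Gamma\) are jointly outer. By Lemma~\ref{lem:outer} and Proposition~\ref{pro:criterion}, \(A\) is simple and~\(\alpha\) is outer and universally weakly inner. It is clear that~\(A\) is unital, nuclear and of density~\(\cc\).

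The state \(\tau\circ E\) is tracial. Let~\(\tau'\) be any tracial state of~\(A\). It restricts to~\(\tau\) on~\(B\), so that \(\pi_{\tau'}(B)''\cong\mathcal R\). Let~\(x_\gamma\) be the image of \(\pi_{\tau'}(u_\gamma)\) under the trace-preserving conditional expectation \(\pi_{\tau'}(A)''\to\mathcal R\). Then \(x_\gamma b=\gamma(b)x_\gamma\) for all \(b\in B\). As~\(\mathcal R\) is a factor, \(x_\gamma\neq0\) implies \(\gamma\in G_\tau\) and hence \(\gamma=1\). So \(\tau'(bu_\gamma)=\tau(bx_\gamma)=0\) for \(\gamma\neq1\). That is, \(\tau'=\tau\circ E\).

The pure product state of~\(B\) associated to a point of~\(X\) is multiplicative on~\(D\). So it is invariant under conjugation by~\(\U(D)\) and hence under~\(G\). Its GNS representation is therefore covariant for~\(\Gamma\) and extends to an irreducible representation of~\(A\) on a separable Hilbert space.

Finally, let~\(H\) be a torsion group. Then~\(\Gamma\) is locally finite. Given a finite subgroup \(\Gamma_0\subseteq\Gamma\) and \(N\in\N\), choose \(M\ge N\) so that each \(\gamma\in\Gamma_0\) is implemented on \(B_{[1,N]}\) by a unitary in \(D_{[1,M]}\). The algebra \(B_{[1,N]}\otimes D_{(N,M]}\) is \(\Gamma_0\)-invariant, and it generates a finite-dimensional \(\Cst\)-algebra together with \((u_\gamma)_{\gamma\in\Gamma_0}\). Hence the dense \(^*\)-subalgebra of~\(A\) spanned by the spaces \(B_{[1,N]}u_\gamma\) is the directed union of its finite-dimensional \(^*\)-subalgebras.
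\end{proof}

\section{Examples coming from Cuntz algebras}
\label{sec:Cuntz}

For an infinite set~\(I\), let~\(\mathcal O_I\) be the universal \(\Cst\)-algebra generated by isometries \((s_i)_{i\in I}\) with orthogonal ranges. It is an inductive limit of copies of Cuntz's algebra~\(\mathcal O_\infty\), see~\cite{Cuntz}, and so it is simple, nuclear and purely infinite. Let~\(I^*\) be the set of finite words in~\(I\). The elements \(s_\mu s_\nu^*\) for \(\mu,\nu\in I^*\) span a dense subalgebra. The projections \(s_\mu s_\mu^*\) generate a commutative \(\Cst\)-subalgebra~\(D\). Each \(t\in\T^I\) defines an automorphism by \(\theta_t(s_i)\defeq t_is_i\). These automorphisms form an abelian group~\(G\) that fixes~\(D\) pointwise. The following fact is well known.

\begin{lemma}\label{lem:gauge}
If \(t\neq1\), then~\(\theta_t\) is outer.
\end{lemma}

\begin{proof}
Represent~\(\mathcal O_I\) on \(\ell^2(I^*)\) by \(s_i\delta_\mu=\delta_{i\mu}\). This representation is irreducible because the strong sum \(1-\sum_is_is_i^*\) is the projection onto the cyclic vector~\(\delta_\emptyset\). The unitary \(W\delta_\mu\defeq t_\mu\delta_\mu\), with \(t_{i_1\dots i_n}\defeq t_{i_1}\dotsm t_{i_n}\), implements~\(\theta_t\). So it suffices to prove \(W\notin\mathcal O_I\). Pick~\(i\) with \(t_i\neq1\). If~\(x\) is a linear combination of elements \(s_\nu s_{\nu'}^*\) and~\(\mu\) is longer than all words that occur in it, then \(\langle x\delta_\mu,\delta_\mu\rangle=\langle x\delta_{\mu i},\delta_{\mu i}\rangle\). The corresponding matrix coefficients of~\(W\) differ by \(\abs{t_i-1}\). Hence \(\norm{W-x}\ge\abs{t_i-1}/2\).
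\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose a set \(\Xi\subseteq\widehat H\) that separates the points of~\(H\) and has \(\abs\Xi\le\abs H\). Let \(I\defeq\Xi\times\omega_1\) and \(B\defeq\mathcal O_I\). For an ordinal \(\xi\le\omega_1\), define \(\sigma^\xi\colon H\to G\) by
\[
\sigma^\xi_h(s_{(\chi,\eta)})\defeq
\begin{cases}\chi(h)s_{(\chi,\eta)}&\text{if }\eta<\xi,\\ s_{(\chi,\eta)}&\text{if }\eta\ge\xi.\end{cases}
\]
Put \(\rho\defeq\sigma^{\omega_1}\), and let~\(\Gamma\) be generated by \(\sigma^\xi(H)\) for \(\xi<\omega_1\). Each \(\gamma\in\Gamma\) fixes \(s_{(\chi,\eta)}\) for all \(\chi\in\Xi\) once~\(\eta\) is large enough. No~\(\rho_h\) with \(h\neq1\) has this property. So \(\rho_h\gamma\neq1\) for \((h,\gamma)\neq(1,1)\), and \(\rho\) and~\(\Gamma\) are jointly outer by Lemma~\ref{lem:gauge}.

Let~\(\varphi\) be a state of~\(B\). The projections \(s_\mu s_\mu^*\) for words of a fixed length are orthogonal. So only countably many words satisfy \(\varphi(s_\mu s_\mu^*)>0\). Choose \(\xi<\omega_1\) so that all of them are words in \(J\defeq\Xi\times\xi\), and put
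\[
q\defeq1-\bigvee_{\mu\in I^*\setminus J^*}s_\mu s_\mu^*\in D^{**}.
\]
Then \(\varphi(q)=1\) by normality. If \(\mu\) or~\(\nu\) is not in~\(J^*\), then \(qs_\mu s_\nu^*q=0\), and \(\rho_h\) and~\(\sigma^\xi_h\) multiply \(s_\mu s_\nu^*\) by scalars. If both words are in~\(J^*\), then \(\rho_h\) and~\(\sigma^\xi_h\) agree on \(s_\mu s_\nu^*\). So~\eqref{eq:shadow} holds with \(\sigma=\sigma^\xi\) and \(w=1\), and~\(\Gamma\) shadows~\(\rho\).

Now Lemma~\ref{lem:outer} and Proposition~\ref{pro:criterion} apply to \(A\defeq B\rtimes\Gamma\). This algebra is nuclear and has density \(\abs\Gamma=\max\{\abs H,\aleph_1\}\). It is purely infinite because this property passes from a simple \(\Cst\)-algebra to its reduced crossed product by an outer action, see, for instance, \cite[Corollary~4.7]{KM26}.
\end{proof}

\begin{remark}
Take \(H=\R\) and let~\(\Xi\) consist of the characters \(t\mapsto\exp(\mathrm it)\) and \(t\mapsto\exp(\mathrm i\sqrt2\,t)\). Then~\(\alpha\) is a point-norm continuous flow. Kishimoto proved in~\cite{KisFlows} that a flow on a simple, unital \(\Cst\)-algebra is inner if a strongly continuous unitary group in the bidual implements it. Our example shows that the continuity of the unitary group cannot be dropped.
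\end{remark}

\section{Examples coming from irrational rotations}
\label{sec:rotation}

Let \(Y\defeq\R/\Z\), and let \(Ty\defeq y+\vartheta\) for an irrational number~\(\vartheta\). Write \(\ee(s)\defeq\exp(2\pi\mathrm is)\) and \(z(y)\defeq\ee(y)\). Define \(\ell\colon Y\to\R\) by \(\ell(y)\defeq y-1/2\) for \(0<y\le1\). This function has Lebesgue integral~\(0\) and satisfies \(\ee(\ell)=-z\). The next lemma removes its jump as far as a given measure is concerned. It is a variant of the classical technique for making measurable cocycles continuous by adding coboundaries, see \cite{Kocergin,Rudolph}. We need it for measures that are not assumed to be invariant.

\begin{lemma}\label{lem:cocycle}
For every Borel probability measure~\(\mu\) on~\(Y\), there are a closed set \(F\subseteq Y\) with \(\mu(F)\ge1/2\) and a function \(c\in\Cont(Y,\R)\) with Lebesgue integral~\(0\) such that
\begin{equation}\label{eq:returns}
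\sum_{l=0}^{n-1}c(T^ly)=\sum_{l=0}^{n-1}\ell(T^ly)\qquad\text{for all }n\ge1,\ y\in F\cap T^{-n}F.
\end{equation}
\end{lemma}

\begin{proof}
Let~\(\mathcal P\) be the space of bounded, left continuous functions \(Y\to\R\) with finitely many discontinuities, equipped with the supremum norm. It contains~\(\ell\). We claim that for \(k\in\mathcal P\) and \(\varepsilon>0\), there are \(c'\in\Cont(Y,\R)\) and \(k'',g\in\mathcal P\) such that
\[
k+g\circ T-g=c'+k'',\qquad\norm{c'}\le\norm k,\qquad\norm{k''}\le\norm k/2,
\]
and~\(g\) vanishes outside an open set of \(\mu\)-measure less than~\(\varepsilon\).

Let~\(P\) be the set of discontinuities of~\(k\). Since~\(T\) has no periodic points, there is \(m\ge1\) such that the sets \(T^{-jm}P\) for \(j=0,1,2,3\) are pairwise disjoint. Let \(O\defeq\bigcup_{y\in P}(y,y+\delta)\) and \(O'\defeq\bigcup_{l=0}^{3m}T^{-l}O\). The open sets~\(O'\) decrease to~\(\emptyset\) as \(\delta\searrow0\). Choose~\(\delta\) so small that \(\mu(O')<\varepsilon\), the intervals \([y,y+\delta]\) for \(y\in P\) are disjoint, and the four sets \(T^{-jm}O\) are disjoint. Let~\(c'\) agree with~\(k\) outside~\(O\) and be affine on each of these intervals. It is continuous because~\(k\) is left continuous, and \(\norm{c'}\le\norm k\). The function \(k'\defeq k-c'\) vanishes outside~\(O\) and has \(\norm{k'}\le2\norm k\). Put
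\[
k''\defeq\frac14\sum_{j=0}^3k'\circ T^{jm},\qquad
g\defeq\frac14\sum_{j=1}^3\sum_{l=0}^{jm-1}k'\circ T^l .
\]
The four summands of~\(k''\) live on disjoint sets, so that \(\norm{k''}\le\norm k/2\). The function~\(g\) vanishes outside~\(O'\), and \(g\circ T-g=k''-k'\). This proves the claim.

Start with \(k_0\defeq\ell\). Recursively, apply the claim to~\(k_r\) and \(\varepsilon=2^{-r-2}\) to get \(c_r\), \(k_{r+1}\), \(g_r\) and an open set~\(O'_r\). The series \(c\defeq\sum_{r\ge0}c_r\) converges uniformly. The closed set \(F\defeq Y\setminus\bigcup_rO'_r\) has \(\mu(F)\ge1/2\). The functions \(f_r\defeq g_0+\dotsb+g_r\) vanish on~\(F\), and
\[
\ell+f_r\circ T-f_r=c_0+\dotsb+c_r+k_{r+1}
\]
converges uniformly to~\(c\). Integration shows that~\(c\) has integral~\(0\). Summation along the orbit segment from~\(y\) to \(T^{n-1}y\) gives~\eqref{eq:returns}, as \(f_r(T^ny)=f_r(y)=0\).
\end{proof}

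Let \(B\defeq\Cont(Y)\rtimes\Z\) be the irrational rotation algebra. It is simple, and \(D\defeq\Cont(Y)\) is maximal abelian in it. Let~\(U\) be the canonical unitary, with \(UfU^*=f\circ T\). For \(f\in\Cont(Y,\T)\), let~\(\theta_f\) be the automorphism that fixes~\(D\) pointwise and maps~\(U\) to~\(fU\). These automorphisms form an abelian group \(G\cong\Cont(Y,\T)\).

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The real vector space of continuous functions \(Y\to\R\) with integral~\(0\) contains the subspace \(\{g-g\circ T:g\in\Cont(Y,\R)\}\). Choose an algebraic complement~\(V\) to this subspace. Put
\[
H\defeq\Z,\qquad\rho_m\defeq\theta_{(-z)^m},\qquad\Gamma\defeq\{\theta_{\ee(v)}:v\in V\}\cong V.
\]

We first check joint outerness. Assume that \(\rho_m\theta_{\ee(v)}=\Ad x\) for some \(x\in\U(B)\). Then~\(x\) commutes with~\(D\). So \(x=z^j\ee(g)\) for some \(j\in\Z\) and \(g\in\Cont(Y,\R)\). Evaluation at~\(U\) gives
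\[
(-z)^m\ee(v)=\ee(g-g\circ T-j\vartheta).
\]
Comparing winding numbers, we get \(m=0\). Then \(v-(g-g\circ T)\) is constant because~\(Y\) is connected. The constant is zero because the integral vanishes. Hence \(v=0\) by the choice of~\(V\).

Next we show that~\(\Gamma\) shadows~\(\rho\). Given a state~\(\varphi\) of~\(B\), apply Lemma~\ref{lem:cocycle} to the measure defined by~\(\varphi|_D\), and put \(q\defeq1_F\). Then \(\varphi(q)\ge1/2\). For \(f\in\Cont(Y,\T)\), \(a\in D\) and \(n\ge1\), we have
\[
q\,\theta_f(aU^n)\,q=a\,1_{F\cap T^{-n}F}\Bigl(\prod_{l=0}^{n-1}f\circ T^l\Bigr)U^n .
\]
By~\eqref{eq:returns}, the result is the same for \(f=\ee(m\ell)=(-z)^m\) and for \(f=\ee(mc)\). The case \(n=0\) is trivial, and the case \(n<0\) follows by taking adjoints. So \(q\rho_m(b)q=q\theta_{\ee(mc)}(b)q\) for all \(b\in B\). Write \(c=v+g-g\circ T\) with \(v\in V\) and \(g\in\Cont(Y,\R)\). Then \(\theta_{\ee(mc)}=\Ad\ee(mg)\circ\theta_{\ee(mv)}\). Thus~\eqref{eq:shadow} holds with \(\sigma_m\defeq\theta_{\ee(mv)}\) and \(w_m\defeq\ee(mg)\).

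By Lemma~\ref{lem:outer} and Proposition~\ref{pro:criterion}, the nuclear \(\Cst\)-algebra \(A\defeq B\rtimes\Gamma\) is simple and~\(\alpha_1\) is universally weakly inner. Since \(\alpha_m(U)=(-z)^mU\), we have \((\alpha_m)_*[U]=[U]+m[z]\) in \(K_1(A)\). It remains to prove that~\([z]\) has infinite order.

Index the canonical unitaries of \(B\rtimes\Gamma\) by \(v\in V\), and let \(Q\defeq\Cont(Y)\otimes\Cst(V)\), where~\(V\) is discrete. For \(s\in[0,1]\), define an automorphism~\(\kappa_s\) of~\(Q\) by
\[
\kappa_s(a\otimes u_v)\defeq a(\,\cdot+s\vartheta)\,\ee(-sv)\otimes u_v .
\]
The relation \(u_vUu_v^*=\ee(v)U\) is equivalent to \(Uu_vU^*=\ee(-v)u_v\). So the universal properties identify~\(A\) with \(Q\rtimes_{\kappa_1}\Z\). The path \((\kappa_s)\) joins~\(\kappa_1\) to the identity. By the Pimsner--Voiculescu exact sequence~\cite{PV}, the kernel of \(K_1(Q)\to K_1(A)\) is the range of \(1-(\kappa_1)_*\), which is zero. The class~\([z]\) has infinite order in \(K_1(Q)\) because the trivial character of~\(V\) maps it to a generator of \(K_1(\Cont(Y))\cong\Z\).
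\end{proof}

\section{C*-irreducible inclusions and dual actions}
\label{sec:inclusions}

Following Rørdam~\cite{Rordam}, an inclusion is \emph{\(\Cst\)-irreducible} if every \(\Cst\)-algebra between its two members is simple. For aperiodic inclusions we refer to~\cite{KM22}. The inclusion of a simple \(\Cst\)-algebra in its reduced crossed product by an outer action has both properties, see \cite[Theorems 4.3 and~5.2]{KM26} and, for \(\Cst\)-irreducibility in the unital case, also~\cite{CS}. So only the numbered assertions in Theorem~\ref{thm:D} need a proof.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let \(v\colon H\to\U(A^{**})\) implement~\(\alpha\), and let \((\lambda_h)_{h\in H}\) be the canonical unitaries in~\(C\). The unitary \(z_h\defeq v_h^*\lambda_h\in C^{**}\) commutes with~\(A\). It also commutes with each~\(\lambda_k\), because~\(H\) is abelian and \(\lambda_kv_h\lambda_k^*=\alpha_k(v_h)=v_kv_hv_k^*=v_h\). So~\(z_h\) is central. The dual action fixes~\(A^{**}\), and hence \(\widehat\alpha_\chi(z_h)=\chi(h)z_h\).

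A factor representation~\(\pi\) of~\(C\) maps~\(z_h\) to a scalar of modulus one, and \(\pi\circ\widehat\alpha_\chi\) maps it to \(\chi(h)\) times this scalar. If \(\chi\neq1\), these scalars differ for some~\(h\). Then the two representations have no nonzero intertwiner. This proves~\ref{D2}.

Let~\(\varphi\) be a pure state of~\(A\) with GNS representation~\(\pi\) and cyclic vector~\(\xi\). The unitary \(\pi(v_h)\) intertwines \(\pi\) and \(\pi\circ\alpha_h\), so that~\(H\) fixes the class of~\(\pi\). The covariant pair \((\pi,\pi\circ v)\) defines an irreducible representation~\(\widetilde\pi\) of~\(C\). The vector states of~\(\xi\) in the representations \(\widetilde\pi\circ\widehat\alpha_\chi\) for \(\chi\in\widehat H\) all extend~\(\varphi\). They are pairwise inequivalent by~\ref{D2}. This proves~\ref{D1}.
\end{proof}

\begin{remark}
Our criterion needs the implementing unitaries to commute with~\(\Gamma\), and it produces only actions of abelian groups. We do not know whether a nonabelian group can have an outer, universally weakly inner action on a simple \(\Cst\)-algebra.
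\end{remark}

\section{Kishimoto's theorem for algebras of small density}
\label{sec:small}

We adapt Kishimoto's argument for separable algebras, replacing its countable induction by a category argument in the state space. We use three known results. First, in a separable compact Hausdorff space, fewer than~\(\pp\) dense open sets have a common point. This is the topological form of Bell's theorem~\cite{Bell}. Secondly, the pure states of a simple, unital, infinite-dimensional \(\Cst\)-algebra are weak-\(*\) dense in its state space, see \cite[11.2.4]{Dixmier}. Thirdly, pure states can be excised \cite[Proposition~2.2]{AAP}: for a pure state~\(\varphi\), a finite set \(\mathcal F\subseteq A\) and \(\varepsilon>0\), there is a positive \(e\in A\) of norm one with \(\norm{e(x-\varphi(x))e}<\varepsilon\) for all \(x\in\mathcal F\).

\begin{lemma}\label{lem:dense}
Let~\(\alpha\) be an outer automorphism of a simple, unital \(\Cst\)-algebra~\(A\), and let \(a\in A\) and \(\varepsilon>0\). Let \(\Omega(a,\varepsilon)\) be the set of states~\(\psi\) for which there are a positive \(d\in A\) of norm one and \(\lambda\in\C\) with
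\[
\psi(d)>1-\varepsilon,\qquad\norm{d(a-\lambda)d}<\varepsilon,\qquad\norm{da\alpha(d)}<\varepsilon .
\]
Then \(\Omega(a,\varepsilon)\) is open and dense in the state space of~\(A\).
\end{lemma}

\begin{proof}
Openness is clear. As~\(A\) has an outer automorphism, it is infinite-dimensional. So it suffices to approximate a pure state~\(\varphi\) on a finite set \(\mathcal F\ni a\) up to a given \(\varepsilon'\in(0,\varepsilon)\). Choose~\(e\) that excises~\(\varphi\) on~\(\mathcal F\) up to \(\varepsilon'/2\). For \(\delta\in(0,1)\), let~\(L\) be the nonzero hereditary subalgebra generated by \((e-1+\delta)_+\). Every positive \(d\in L\) of norm one satisfies \(\norm{ed-d}\le\delta\). So if~\(\delta\) is small enough, then \(\norm{d(x-\varphi(x))d}<\varepsilon'\) for all such~\(d\) and all \(x\in\mathcal F\). By Theorem~\ref{thm:Kishimoto}.\ref{K1}, one of these elements~\(d\) has \(\norm{da\alpha(d)}<\varepsilon\). Let~\(\psi\) be a state with \(\psi(d)=1\). Then \(\psi\in\Omega(a,\varepsilon)\), and
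\[
\abs{\psi(x)-\varphi(x)}=\abs{\psi(d(x-\varphi(x))d)}<\varepsilon'\qquad\text{for }x\in\mathcal F.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
The given representation is faithful, so the convex hull of its vector states is dense in the state space. Hence the state space is a separable compact Hausdorff space. Let \(A_0\subseteq A\) be dense with \(\abs{A_0}<\pp\). By Lemma~\ref{lem:dense} and Bell's theorem, some state~\(\psi\) belongs to \(\Omega(a,1/n)\) for all \(a\in A_0\) and \(n\in\N\). Let~\(\pi\) be its GNS representation and~\(\xi\) the cyclic vector.

Fix \(a\in A_0\), and let \(d_n\) and~\(\lambda_n\) witness \(\psi\in\Omega(a,1/n)\). Then \(\pi(d_n)\xi\to\xi\). The numbers~\(\lambda_n\) are bounded by \(\norm a+1\), and so \(\lambda_n\to\psi(a)\). If \(S\in\pi(A)'\), then
\[
\langle\pi(a)S\xi,\xi\rangle=\lim\langle\pi(d_nad_n)S\xi,\xi\rangle
=\lim\lambda_n\langle\pi(d_n^2)S\xi,\xi\rangle=\psi(a)\langle S\xi,\xi\rangle .
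\]
This holds for all \(a\in A_0\), so that \(S\xi\in\C\xi\) and~\(S\) is a scalar. Thus~\(\psi\) is pure. If, instead, \(S\) is a bounded operator with \(S\pi(x)=\pi(\alpha(x))S\) for all \(x\in A\), then
\[
\langle\pi(a)S\xi,\xi\rangle=\lim\langle\pi(a)S\pi(d_n)\xi,\pi(d_n)\xi\rangle
=\lim\langle\pi(d_na\alpha(d_n))S\xi,\xi\rangle=0
\]
for all \(a\in A_0\). So \(S\xi=0\) and hence \(S=0\). Therefore, \(\pi\) and \(\pi\circ\alpha\) are inequivalent. In particular, no unitary in~\(A^{**}\) implements~\(\alpha\).
\end{proof}

\begin{corollary}
If ZFC is consistent, then it does not decide whether there is a simple, unital \(\Cst\)-subalgebra of \(\mathbb B(\ell^2)\) of density~\(\aleph_1\) with an outer, universally weakly inner automorphism.
\end{corollary}

\begin{proof}
Under the Continuum Hypothesis, Theorem~\ref{thm:A} provides one. Martin's Axiom together with \(\cc>\aleph_1\) implies \(\pp>\aleph_1\), and then Theorem~\ref{thm:E} says that there is none.
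\end{proof}

\end{document}
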